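\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}

\begin{document}
\title{Obstructions to filling a Ricci-flat cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y^{n-1}$ be a nonnegatively curved Einstein manifold whose curvature is not too large and whose injectivity radius is not too small. We prove that no complete manifold with $Ric\geq0$, other than $\mathbb R^n$, converges to the cone over $Y$ faster than B\"ohm's metrics converge to their cones. Consequently the cones over $\mathbb{CP}^k$ and $\mathrm{Spin}(k)$, for large $k$, have no asymptotically conical Ricci-flat filling of any topology. For flat cones we obtain an optimal bound with no K\"ahler or spin hypothesis: the group at infinity of a non-flat Ricci-flat ALE manifold of dimension $n\geq24$ has order at least $n/2$. This gives a curvature bound along the Ricci flow.
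\end{abstract}
\maketitle

\section{Introduction}

Let $(Y,g_Y)$ be a closed connected manifold of dimension $n-1$ with $Ric=(n-2)g_Y$, so that the cone metric $g_C=d\rho^2+\rho^2g_Y$ is Ricci-flat. A complete connected manifold $(M,g)$ \emph{fills $C(Y)$ with order $\tau>0$} if the complement of a compact set is identified with $(\rho_0,\infty)\times Y$ and
\[
|\nabla^k(g-g_C)|=O(\rho^{-\tau-k}),\qquad k\geq0 .
\]
If $Y=S^{n-1}/\Gamma$, then $M$ is called ALE with group $\Gamma$ at infinity.

Fillings occur as blow-up limits, and excluding them bounds curvature. Ruan, Zhang and Zhang \cite{RZZ} did this for the K\"ahler-Ricci flow and for the odd dimensional Ricci flow under critical integral curvature bounds. They used two facts about a non-flat Ricci-flat ALE manifold:
\begin{itemize}
\item[(1)] if it is K\"ahler of complex dimension at least three, it is a resolution of its cone \cite{Ti};
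\item[(2)] its dimension is even \cite{An}.
\end{itemize}
The second fact is topological: $\mathbb{RP}^{2k}$ does not bound. Calabi-Yau fillings have since been classified \cite{CH}, spinors give rigidity under suitable hypotheses \cite{Na}, and in dimension four Yan \cite{Ya} has proved that $|\Gamma|=2$ forces the Eguchi-Hanson metric. In this paper we give an obstruction which assumes nothing about the topology or the holonomy of $M$. For $n\geq11$ put
\[
\tau_*=\tfrac12\Big(n-2-\sqrt{(n-2)(n-10)}\Big).
\]
Then $\tau_*>2$, and $\tau_*\to2$ as $n\to\infty$.

\begin{theorem}\label{t1}
Let $n\geq16$, and assume that
\[
0\leq \sec(g_Y)\leq\frac{n-5}{10},\qquad \inj(Y)\geq\frac{4\pi}{n+2}.
\]
If $(M,g)$ has $Ric\geq0$ and fills $C(Y)$ with order $\tau>\tau_*$, then $M$ is isometric to $\mathbb R^n$.
\end{theorem}

The exponent is optimal. B\"ohm's Ricci-flat metrics on $\mathbb R^{k+1}\times S^k$ \cite{Bo} fill $C(S^k\times S^k)$ with order $\tau_*$, and this link satisfies the hypotheses for large $k$. The injectivity radius cannot be omitted either, as the Calabi metric below shows.

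Call $Y$ \emph{linearly stable} if $\nabla^*\nabla-2\mathring{Rm}$ is nonnegative on transverse traceless tensors.

\begin{corollary}\label{c1}
If $Y$ is as in Theorem \ref{t1}, is linearly stable, and is not the round sphere, then no Ricci-flat manifold fills $C(Y)$ with any positive order. This applies to $\mathbb{CP}^k$ for $k\geq22$ and to $\mathrm{Spin}(k)$ for $k\geq13$.
\end{corollary}

These links are simply connected. The group $\mathrm{Spin}(k)$ bounds, and so does $\mathbb{CP}^k$ for odd $k$, so the obstruction is not topological. The corollary is a Riemannian counterpart of the rigidity behind (1). It contrasts with the theory of minimal hypersurfaces, where every minimizing cone with an isolated singularity is approximated by smooth minimizers \cite{HS}.

For flat cones the method is precise enough to reach the best constant.

\begin{theorem}\label{t2}
Let $M$ be a non-flat Ricci-flat ALE manifold of dimension $n\geq24$, with group $\Gamma$ at infinity. Then $S^{n-1}/\Gamma$ has a closed geodesic of length less than $4\pi/(n-2)$, and
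\[
|\Gamma|\geq n/2 .
\]
The same holds if $Ric\geq0$ and $M$ is ALE of order $\tau>\tau_*$.
\end{theorem}

In every even dimension, Calabi's metric on the canonical bundle of $\mathbb{CP}^{n/2-1}$ \cite{Ca} has $|\Gamma|=n/2$. For crepant resolutions the inequality follows from the existence of an element of age one in $\Gamma$ (cf.\ \cite{Jo}). The length bound resembles the systolic inequality of Brendle and Hung \cite{BrH}, which concerns scalar curvature and toroidal boundaries.

Theorem \ref{t2} gives an even dimensional analogue of \cite[Theorem 1.2]{RZZ}, which also covers infinite time. Let $\omega_n$ be the volume of the Euclidean unit ball.

\begin{theorem}\label{t3}
Let $g(t)$, $t\in[0,T)$, $T\leq\infty$, be a Ricci flow, normalized or not, on a closed manifold of dimension $n\geq24$. Suppose that the scalar curvature and $\int|Rm|^{n/2}dv_t$ are uniformly bounded. Suppose also that, for some $v_0>2/n$ and $r_0>0$, every ball of radius $r\leq r_0$ has volume at least $v_0\omega_nr^n$ at every time. Then $|Rm|$ is uniformly bounded.
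\end{theorem}

To prove Theorems \ref{t1} and \ref{t2}, we map $M$ by a $1$-Lipschitz map to a modified cone. Its radial two-planes resemble Hamilton's cigar, and its vertex is nonpositively curved. Repeated averaging with the heat kernel pushes the image off the vertex, which contradicts degree theory. We have taken from Lee and Tam \cite{LT} the principle that a heat flow of maps preserves a Lipschitz bound when the Ricci curvature of the domain dominates that of the target. Our averaging uses Sturm's barycenters \cite{St} and the gradient estimate of Bakry and Ledoux \cite{BL}. Its new feature is a radial correction depending on the largest eigenvalue of a covariance matrix. With this correction only one angular direction feels the curvature of the cigar.

In \S2 we deduce Theorems \ref{t1} and \ref{t2} from a single proposition, which is proved in \S3. The proof of Theorem \ref{t3} and some remarks are in \S4.

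\section{Proof of Theorems \ref{t1} and \ref{t2}}

Write $N=n-2$. Then $x(N-x)>2N$ exactly when $\tau_*<x<N-\tau_*$. For a smooth function $j:[0,1]\to(0,N)$, let $\bar j(y)$ be its average over $[y,1]$, and put
\[
\Omega_j=1+\tfrac12(N-\bar j)(1-y),\qquad J=j\,\frac{N+2-\bar j}{N+j}.
\]
Given $\Lambda\geq1$, consider the inequality
\begin{equation}\label{adm}
\max_{0\leq\sigma\leq1}\Big(\min\{1,\Lambda\sigma^2\}-\Omega_j(\sigma-\sqrt y)_+^2\Big)<y\big(y+J(1-y)\big).
\end{equation}
The left side is at most $1$. When $\Omega_j>\Lambda$ it is also at most $\Lambda\Omega_jy/(\Omega_j-\Lambda)$. So \eqref{adm} holds at $y\in(0,1)$ if either
\begin{equation}\label{ab}
\text{(a)}\quad y(J-1)>1,\qquad\text{or}\qquad
\text{(b)}\quad \frac1{\Omega_j}+\frac1{y+J(1-y)}<\frac1\Lambda .
\end{equation}
We call $j$ \emph{$\Lambda$-admissible} if \eqref{adm} holds on $(0,1)$, (a) holds at $y=1$, and (b) holds at $y=0$. This condition is open in the $C^0$ topology. Note that (a) at $y=1$ means $\tau_*<j(1)<N-\tau_*$.

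Both theorems rest on the following result.

\begin{proposition}\label{main}
Let $j$ be $\Lambda$-admissible, and assume $0\leq\sec(g_Y)\leq\Lambda$ and $\inj(Y)\geq\pi/\Omega_j(0)$. If $M$ has $Ric\geq0$ and fills $C(Y)$ with order $\tau>\tau_*$, then $M$ is isometric to $\mathbb R^n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $j=N/2$ and $\Lambda=(N-3)/10$. Then $J=(N+4)/6$ and $\Omega_j=1+N(1-y)/4$, so $\Omega_j(0)=(n+2)/4$. For $y>6/(N-2)$ we have (a). For $y\leq6/(N-2)$, since $N\geq14$,
\[
y+J(1-y)\geq\frac{N-2}6,\qquad \Omega_j\geq\frac{N-2}4-\frac3{N-2}\geq\frac{N-3}4,
\]
and (b) follows. So Proposition \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Kr\"oncke and Szab\'o \cite{KS} proved that a Ricci-flat filling of positive order of the cone over a linearly stable link has order at least $n-2$ in suitable coordinates. Since $n-2>\tau_*$, Theorem \ref{t1} applies.

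The listed spaces are linearly stable by Koiso \cite{Ko}. With our normalization, the maximal sectional curvature $\Lambda$ is less than $4$ for $\mathbb{CP}^k$ and equals $N/(k-2)$ for $\mathrm{Spin}(k)$. In both cases the injectivity radius is $\pi/\sqrt\Lambda$. The hypotheses follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
A Ricci-flat ALE manifold has order $n$ \cite{KS}, so it suffices to treat the case $Ric\geq0$, $\tau>\tau_*$. Take $\Lambda=1$ and $j=(5+6y)/4$. Then $\bar j=2+3y/4$ and $\Omega_j(0)=N/2$. For $N\geq22$,
\[
\Omega_j\geq10-9y,\qquad J\geq\tfrac76(1+y).
\]
For the second inequality, note that $J$ increases with $N$. For $N=22$, clearing the denominator gives a concave quadratic which is positive at $y=0$ and $y=1$. In particular (a) holds at $y=1$.

Condition (b) says $(\Omega_j-1)(J-1)(1-y)>1$. The left side is at least $\frac32(1+7y)(1-y)^2$. This function is log-concave and exceeds $1$ at $y=0$ and at $y=16/25$. So (b) holds on $[0,16/25]$.

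Let $16/25\leq y<1$. Then $(10-9y)(1-\sqrt y)<1$, so the function $\sigma^2-(10-9y)(\sigma-\sqrt y)_+^2$ increases on $[0,1]$. Since $(1+\sqrt y)^2\leq2(1+y)$, the left side of \eqref{adm} is at most
\[
1-\frac{(10-9y)(1-y)^2}{2(1+y)} .
\]
The right side equals $1-(1-y)(1-y(J-1))$. It therefore suffices to prove
\[
\frac{y(1+7y)}6+\frac{(10-9y)(1-y)}{2(1+y)}>1,
\]
that is, $7y^3+35y^2-62y+24>0$. Using $y^3\geq\frac{27}{16}y-\frac{27}{32}$, this follows from $1120y^2-1606y+579>0$. That quadratic has negative discriminant.

Thus $j$ is $1$-admissible. As $M$ is not flat, Proposition \ref{main} gives $\inj(S^{n-1}/\Gamma)<2\pi/N$. So some $\gamma\neq1$ in $\Gamma$ moves a point of the sphere by less than $4\pi/N$, which gives the closed geodesic. An element of order $k>1$ acting freely moves every point by at least $2\pi/k$. Hence $|\Gamma|>n/2-1$. In particular $|\Gamma|>2$, so $n$ is even and $|\Gamma|\geq n/2$.
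\end{proof}

\section{Proof of Proposition \ref{main}}

We may assume $\tau<n$. We first construct the target of our maps. Given functions $\Omega,y$ of $w\geq0$, write
\[
D=\Omega\,w\,\frac{d}{dw},\qquad K=-D\Omega,\qquad \kappa=Dy-y(\Omega-y).
\]

\begin{lemma}\label{prof}
There are constants $c>\Omega_j(0)$, $\eta>0$, $w_1>0$, $\gamma\in(2,\tau)$, and smooth functions $\Omega>1$, $b\geq1$ and $y,a\in[0,1]$ of $w$, with the following properties. We have $\Omega=b=c$ and $y=a=0$ on $[0,2w_1]$. For large $w$, $b=1$ and $\Omega-1$, $1-y$, $1-a$, $K$ are comparable to $w^{-\gamma}$. All $D$-derivatives of the four functions are bounded. Finally, for all $\xi,\sigma\in[0,1]$,
\begin{gather}
\kappa\geq0,\qquad b(1-a)\leq\Omega-y,\label{P1}\\
(b^2-Db-\Omega b)\xi^2+2b\xi\big(Da-(\Omega-y)a\big)\leq\kappa-\frac{1+\eta}NK_+,\label{P2}\\
\min\{1,\Lambda\sigma^2\}-\Omega b(\sigma-a)_+^2\leq\Omega y-\frac{1+\eta}NK_+.\label{P3}
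\end{gather}
\end{lemma}

\begin{proof}
We begin by changing $j$ twice. First subtract a small constant. This keeps $j$ admissible and increases $\Omega_j(0)$. Fix $c$ strictly between the old and the new value; then $c>\Lambda$.

Next let $q=1-y$, and take $j_1$ slightly less than $N-\tau_*$. Replace $j$ by $j+\chi(q)(j_1-j)$, where the cutoff $\chi$ equals $1$ near $q=0$, vanishes for $q\geq q_0$, and has $|q\chi'|$ small. On a small fixed interval $q\leq q_1$, the new $j$ stays in a compact subset of $(\tau_*,N-\tau_*)$, and $|\bar j-j|\leq\sup_{q\leq q_1}|q\,\partial_qj|$ is small. So $J$ stays above a constant greater than $2$, and (a) holds there. For $q\geq q_1$, the functions $J$ and $\Omega_j$ change by $O(q_0/q_1)$. Thus for $q_0\ll q_1$ the new $j$ is admissible, and still $\Omega_j(0)>c$.

For small $\varepsilon>0$ define $y(w)\in(0,1)$ by
\[
\Omega=\Omega_j(y),\qquad Dy=(1+\varepsilon)\frac{2N}{N+j}\,y(\Omega-y),
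\]
and put $a=\sqrt y$, $b=1$. As $w\to\infty$ we have $1-y\asymp w^{-\gamma}$, where
\[
\gamma=(1+\varepsilon)\frac{N(N+2-j_1)}{N+j_1}.
\]
This decreases to $\tau_*$ as $j_1\uparrow N-\tau_*$ and $\varepsilon\downarrow0$, so we may arrange $2<\gamma<\tau$. Since $K=\frac12(N-j)Dy$, we find
\begin{gather*}
\kappa-\frac KN=\varepsilon y(\Omega-y),\qquad
Da-(\Omega-y)a=\Big(\frac{(1+\varepsilon)N}{N+j}-1\Big)(\Omega-y)a<0,\\
\Omega y-\frac KN=y(y+Jq)+O(\varepsilon yq).
\end{gather*}
The two sides of \eqref{adm} differ by at least a positive multiple of $yq$. This follows from (a) near $y=1$, from (b) near $y=0$, and from compactness in between. As $K=O(yq)$, the inequalities \eqref{P1}--\eqref{P3} hold for small $\varepsilon$ and smaller $\eta$.

It remains to modify these functions near $w=0$. For small $w$, the quantities
\[
\kappa-\frac{1+\eta}NK,\qquad
\Omega y-\frac{1+\eta}NK-\frac{\Lambda\Omega a^2}{\Omega-\Lambda},\qquad Dy-\Omega y,\qquad a\big((\Omega-y)a-Da\big)
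\]
all exceed a positive multiple of $y$. Moving towards $w=0$, we make five changes on successive intervals, starting at a sufficiently small $w$.
\begin{enumerate}
\item Cut off $d\Omega/dw$, so that $\Omega$ becomes a constant $\Omega_0>c$. This changes $\Omega$ arbitrarily little and does not increase $K$, so the four lower bounds persist.
\item Replace $a$ by $\chi a$, where $\chi$ is a cutoff with $|D\chi|$ small. The left side of \eqref{P2} is at most $|D\chi|^2y/(\Omega_0-1)\leq\kappa$. The left side of \eqref{P3} does not increase.
\item Replace $y$ by $\chi y$, where $\chi$ is an increasing cutoff. The new $\kappa$ is at least $\chi(Dy-\Omega_0y)\geq0$.
\item Raise $b$ from $1$ to $c$, so slowly that $|Db|\leq b(\Omega_0-b)$.
\item Lower $\Omega$ monotonically to $c$. Here $K\leq0$.
\end{enumerate}
In the last three steps $a=0$ and $\Lambda\leq\Omega b$, so \eqref{P3} holds. The second inequality of \eqref{P1} is clear in every step.
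\end{proof}

Let $Z$ be $[0,\infty)\times Y$, with $\{0\}\times Y$ collapsed to a vertex, and with the metric
\[
\Omega^{-2}dw^2+w^2g_Y=dr^2+w^2g_Y .
\]
Thus $dw/dr=\Omega$ and $d^2w/dr^2=-K/w$. Define $R$ by $DR=yR$ and $R=1$ near the vertex. It is Lipschitz, and $R\asymp1+w$. Fix $m\in(2,\gamma)$, and for a large constant $B$ put
\[
U=\tfrac12(w^m+B^m)^{2/m},\qquad \vartheta=\frac{w^m}{w^m+B^m}.
\]
From now on $C$ and the constants in $O(\cdot)$ depend only on $Y$, the data of Lemma \ref{prof}, $m$ and $B$.

We use the following standard properties of the heat semigroup $P_t=e^{t\Delta}$ on a complete $n$-manifold with $Ric\geq0$ (see \cite{BL,BGL,LY}). For locally Lipschitz $f$ such that $f$ and $\nabla f$ have polynomial growth,
\begin{gather}
|\nabla P_tf|^2+\frac{2t}n(\Delta P_tf)^2\leq P_t|\nabla f|^2,\label{H1}\\
2t|\nabla P_tf|^2\leq P_t(f^2)-(P_tf)^2\leq2tP_t|\nabla f|^2,\label{H2}\\
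P_t\big(d(p,\cdot)^k\big)(p)\leq C(n,k)\,t^{k/2}.\label{H3}
\end{gather}

\begin{lemma}\label{step}
Let $B$ be large and then $\delta$ small. Let $M^n$ be complete with $Ric\geq0$, and let $\Phi:M\to Z$ be $1$-Lipschitz. There are a locally Lipschitz map $\Phi^+:M\to Z$ and a function $s$ on $M$, with $0<s\leq C\delta R$, such that $d(\Phi^+,\Phi)\leq C\delta R$ and
\begin{gather}
|d\Phi^+|\leq1-C^{-1}\delta^2K_++C\delta^{5/2}\quad\text{a.e.},\label{lip}\\
U\circ\Phi^+\geq P_{s^2/2}(U\circ\Phi)-\tfrac n2s^2+C^{-1}\delta^2(1-\vartheta)R^2-C\delta^3R^2.\label{bar}
\end{gather}
Here $|d\Phi^+|$ is the operator norm, and $K,\vartheta,R$ are evaluated at $\Phi^+$.
\end{lemma}

\begin{proof}
\emph{Step 1. Definition of $\Phi^+$.}
Define $s=s(p)$ by
\[
s=\delta P_{s^2/2}(R\circ\Phi)(p).
\]
By \eqref{H1} the right side is a contraction in $s$. So $s$ is unique and smooth, and $s=\delta R(\Phi(p))(1+O(\delta))$. For a function $f$ on $Z$ write $\E f=P_{s^2/2}(f\circ\Phi)(p)$.

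A dot denotes the derivative in a fixed unit direction at $p$, and $\partial\E f$ is this derivative of $\E f$ with $f$ held fixed. By \eqref{H1} and the Cauchy-Schwarz inequality,
\begin{equation}\label{key}
|\partial\E f|^2\leq(1+n\dot s^2)\,\E|df|^2,
\end{equation}
where $|df|$ is the local Lipschitz constant. In particular $\dot s=O(\delta)$. By \eqref{H3}, the distance to $\Phi(p)$ has $k$-th moment $O(s^k)$. This controls all Taylor remainders below, as well as the contribution of the region where the expansions are not valid.

The space $Z$ also carries the metric $c^{-2}dw^2+w^2g_Y$. This is bi-Lipschitz to the first metric and agrees with it on $\{w\leq2w_1\}$. It is the Euclidean cone over $(Y,c^2g_Y)$, which has curvature at most $1$ and injectivity radius greater than $\pi$. So the cone is CAT(0) \cite[II.3.14, II.4.16]{BH}. Let $(\hat w,\bar\theta)$ be the barycenter in this cone of the probability measure $\E$, and let $\hat r$ be its $r$-coordinate. The barycenter is $1$-Lipschitz for the $W_1$ distance \cite[Theorem 6.3]{St}. So it is at distance $O(s)$ from $\Phi(p)$, and by \eqref{key} it is $C$-Lipschitz in $p$. The cosine law gives
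\begin{equation}\label{var}
\hat w\leq\E w,\qquad \E w^2-\hat w^2=O(s^2).
\end{equation}

Put $\bar r=\E r$ and $\bar w=w(\bar r)$. Suppose that $\bar w\geq w_1/2$, and let $h=s/\bar w\asymp\delta$. For $\theta\in Y$ with $d(\bar\theta,\theta)<\pi/c$, set
\[
v=\exp_{\bar\theta}^{-1}\theta,\qquad V=\frac{\sin(c|v|)}{c|v|}\,v,
\]
and set $V=0$ otherwise. Then $V$ is Lipschitz in $(\bar\theta,\theta)$. Define
\[
z=(z_0,z')=(r-\bar r,\;wV),\qquad G=s^{-2}\,\E[z\otimes z].
\]
The equation of the barycenter is $\E z'=0$, so $\E z=0$. By \eqref{H2},
\begin{equation}\label{GI}
0\leq G\leq(1+C\delta)I .
\end{equation}
Denote the blocks of $G$ by $G_{00}\in\mathbb R$, $G_0\in T_{\bar\theta}Y$ and $G'$. Let $\mu$ be the largest eigenvalue of $G'$, and put
\begin{gather*}
\sigma=\sqrt{(\tr G'-\mu)/N},\qquad \xi=(\sigma-a)_+,\\
S=y(n-G_{00})+(\Omega-y)\mu+Nb\,\xi^2,\qquad \tilde r=\bar r-\frac{s^2}{2\bar w}S .
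\end{gather*}
Here and below $\Omega,y,a,b,K,\kappa$ are evaluated at $\bar w$.

If $w_1/2\leq\bar w\leq w_1$, then $S=c\tr G'$. Both $\hat r$ and $\tilde r$ then equal $\bar r(1-\frac12c^2\E|V|^2)+O(\delta^3)$. Choose a cutoff $\chi(\bar w)$ which is $0$ for $\bar w\leq w_1/2$ and $1$ for $\bar w\geq w_1$. In the coordinates $(r,\theta)$, define
\[
\Phi^+=\big((1-\chi)\hat r+\chi\tilde r,\ \bar\theta\big).
\]
Since $\hat r-\tilde r=O(\delta^3)$ on the overlap, it suffices to prove \eqref{lip} and \eqref{bar} for $(\hat r,\bar\theta)$ where $\bar w\leq w_1$, and for $(\tilde r,\bar\theta)$ where $\bar w\geq w_1/2$.

\emph{Step 2. The Lipschitz bound near the vertex.}
Let $\bar w\leq w_1$. The set $\{w\geq2w_1\}$ has measure $O(\delta^6)$, and $R$ is constant off this set. So $\dot s=O(\delta^3)$. By \eqref{key}, $|\partial\E f|\leq1+C\delta^3$ for every $f$ which is $1$-Lipschitz on the cone. Kantorovich duality and the contraction property of barycenters give \eqref{lip}.

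\emph{Step 3. The derivative away from the vertex.}
Let $\bar w\geq w_1/2$, and let $p$ be a point where all our locally Lipschitz functions are differentiable. Put $\tilde w=w(\tilde r)$, and write
\[
(\dot{\tilde r},\ \tilde w\dot{\bar\theta})=L\zeta,\qquad \zeta=(\alpha,\beta e),\qquad \alpha^2+\beta^2=|e|=1,\quad L\geq0 .
\]
We must bound $L$.

Let $\mathcal R=Rm_Y(\cdot,v)v$, and let $\mathcal C$ be the differential of $v\mapsto-c^2|v|^2v/6$. After parallel transport to $\bar\theta$, Jacobi field expansions give
\[
d_\theta V=I+\tfrac16\mathcal R+\mathcal C+O(|v|^3),\qquad
-\nabla_{\bar\theta}V=I-\tfrac13\mathcal R+\mathcal C+O(|v|^3).
\]
Also $\tilde w/\E w=1-\frac12h^2(\Omega S-KG_{00})+O(\delta^3)$. Differentiating $\E z'=0$, we obtain
\begin{gather}
\tilde w\langle\dot{\bar\theta},e\rangle=\partial\E\langle z',e'\rangle+O(\delta^3),\label{ang}\\
e'=\big(1-\tfrac12h^2(\Omega S-KG_{00})\big)\big(I+\tfrac13\E\mathcal R-\E\mathcal C\big)e.\notag
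\end{gather}

Let $\nu$ be a unit eigenvector of $G'$ for $\mu$; then $\dot\mu=\dot G'(\nu,\nu)$. So the derivative of $S$ with respect to $G'$ is
\[
A=(\Omega-y)\,\nu\otimes\nu+b(1-a/\sigma)_+(I-\nu\otimes\nu).
\]
If $\sigma=0$, then $\xi^2$ has zero derivative and the second term is omitted. We have
\begin{equation}\label{tr}
\langle A,G'\rangle=(\Omega-y)\mu+Nb\xi\sigma,\qquad \tr(A^2G')=(\Omega-y)^2\mu+Nb^2\xi^2 .
\end{equation}
Apply \eqref{key} to $R-R'(\bar r)r$. This gives $\dot s=hy\,\dot{\bar r}+O(\delta^2)$. Moreover $\E[wz']=\Omega s^2G_0+O(\bar w^2\delta^3)$. Hence
\begin{equation}\label{rad}
\dot{\tilde r}=\partial\E f_0-\tfrac12h^2W\dot{\bar r}+h^2\Omega\langle AG_0,\bar w\dot{\bar\theta}\rangle+O(\delta^3),
\end{equation}
where
\begin{gather*}
f_0=z_0+\frac{yz_0^2-\langle Az',z'\rangle}{2\bar w},\\
W=DS-\Omega S+2y\big(S+yG_{00}-\langle A,G'\rangle\big).
\end{gather*}
In $DS$ the matrix $G$ is held fixed. The last term of $W$ comes from $\dot s$, and the third term of \eqref{rad} comes from the dependence of $z'$ on $\bar\theta$.

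By \eqref{key}, \eqref{ang} and \eqref{rad}, $L\leq1+O(\delta)$. If $L\leq1-\delta$ there is nothing to prove. So assume $L=1+O(\delta)$. Then $(\dot{\bar r},\bar w\dot{\bar\theta})=\zeta+O(\delta)$ and $\partial\E\langle z,\zeta\rangle=1+O(\delta)$. By \eqref{H1}, the variation of $s$ contributes $O(\delta)$ to the last quantity. The first inequality of \eqref{H2} therefore gives $G(\zeta,\zeta)\geq1-C\delta$. With \eqref{GI} this implies
\begin{equation}\label{eig}
G\zeta=\zeta+O(\delta^{1/2}).
\end{equation}

Put $f=\alpha f_0+\beta\langle z',e'\rangle$. Up to third order, the radial and angular parts of its gradient are
\begin{gather*}
\alpha\Big(1+\frac{yz_0}{\bar w}-\frac{\Omega\langle Az',z'\rangle}{\bar w^2}\Big)
+\beta\Big(\frac\Omega{\bar w}-\frac{(K+\Omega^2)z_0}{\bar w^2}\Big)\langle z',e\rangle,\\
\big(I+\tfrac16\mathcal R+\mathcal C\big)\Big(\beta e'-\frac{\alpha}{\bar w}Az'\Big).
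\end{gather*}
Square these and average, using $\E z=0$. The terms containing $\mathcal C$ cancel. Inserting the result in \eqref{key}, and using \eqref{ang} and \eqref{rad}, we get
\[
L\leq1+\tfrac12h^2Q+O(\delta^3),\qquad Q=\alpha^2Q_0+2\alpha\beta Q_1+\beta^2Q_2,
\]
where
\begin{align*}
Q_0&=y^2G_{00}+\tr(A^2G')-2\Omega\langle A,G'\rangle-W+ny^2,\\
Q_1&=\Omega\langle AG_0,e\rangle-\big(K+\Omega(\Omega-y)\big)\langle G_0,e\rangle,\\
Q_2&=\Omega^2G'(e,e)+KG_{00}-\Omega S+\tr\big(Rm_Y(\cdot,e)e\circ G'\big).
\end{align*}

\emph{Step 4. The sign of $Q$.}
We argue as if $0\leq G\leq I$ and $G\zeta=\zeta$. By \eqref{GI} and \eqref{eig}, this changes each of the following inequalities by $O(\delta^{1/2})$. Substituting \eqref{tr} gives the identity
\begin{align*}
Q_0={}&K\mu-\kappa(n-G_{00}-\mu)\\
&+N\Big[(b^2-Db-\Omega b)\xi^2+2b\xi\big(Da-(\Omega-y)a\big)\Big].
\end{align*}
Since $\kappa\geq0$ and $n-G_{00}-\mu\geq N$, \eqref{P2} yields
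\[
Q_0\leq K\mu-(1+\eta)K_+ .
\]

Next, $G\zeta=\zeta$ gives $\alpha G_0=\beta(I-G')e$. The matrix $A$ commutes with $I-G'\geq0$, and $A\leq(\Omega-y)I$ by \eqref{P1}. Therefore
\[
\alpha\beta Q_1\leq-\alpha\beta K\langle G_0,e\rangle,\qquad \alpha\beta\langle G_0,e\rangle\geq0 .
\]

For $Q_2$, put $\mu_e=G'(e,e)$ and $\sigma_e^2=(\tr G'-\mu_e)/N$, so that $\sigma\leq\sigma_e\leq1$. As $0\leq\sec(g_Y)\leq\Lambda$ and $Ric(g_Y)=Ng_Y$, the curvature term in $Q_2$ is at most $N\min\{1,\Lambda\sigma_e^2\}$. The other terms are
\[
KG_{00}-\Omega y(n-G_{00}-\mu_e)-\Omega\big[(\Omega-y)(\mu-\mu_e)+Nb\xi^2\big].
\]
By \eqref{P1}, the function $x\mapsto b(\sqrt x-a)_+^2$ has slope at most $\Omega-y$ on $[0,1]$. Since $\mu-\mu_e=N(\sigma_e^2-\sigma^2)$, the square bracket is at least $Nb(\sigma_e-a)_+^2$. Now \eqref{P3} yields
\[
Q_2\leq KG_{00}-(1+\eta)K_+ .
\]

Adding the three estimates,
\[
Q\leq K\big(\alpha^2\mu-2\alpha\beta\langle G_0,e\rangle+\beta^2G_{00}\big)-(1+\eta)K_+ .
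\]
The factor multiplying $K$ is nonnegative because $G\geq0$ and $\mu\geq\mu_e$. It is at most $1$ because $\alpha\beta\langle G_0,e\rangle\geq0$. Thus $Q\leq-\eta K_++O(\delta^{1/2})$, and \eqref{lip} follows.

\emph{Step 5. Proof of \eqref{bar}.}
In this step $C_0$ denotes constants independent of $B$. Where $\bar w\geq w_1/2$,
\[
\E U-U(\tilde r)=\tfrac12s^2\big(U_{rr}G_{00}+U_rS/\bar w\big)+O(\delta^3R^2).
\]
We have
\[
U_r=\vartheta^{1-2/m}w\Omega,\qquad U_{rr}=\vartheta^{1-2/m}\big(\Omega^2-K+(m-2)(1-\vartheta)\Omega^2\big).
\]
For $0\leq G\leq I$ we also have $S\leq n-G_{00}+C_0(1+w)^{-\gamma}$. Using the concavity of $\vartheta\mapsto\vartheta^{1-2/m}$, we obtain
\[
U_{rr}G_{00}+\frac{U_rS}{w}\leq n-(m-2)\Big(\frac nm-1\Big)(1-\vartheta)+C_0\vartheta^{1-2/m}(1+w)^{-\gamma}.
\]
Treating $w\leq B$ and $w\geq B$ separately, we see that the last term is at most $C_0B^{2-m}(1-\vartheta)$. Since $2<m<n$, this proves \eqref{bar} for large $B$.

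Now let $\bar w\leq w_1$. We have $U_w(0)=0$, and $0\leq U_{ww}\leq C_0B^{2-m}$ on $[0,2w_1]$. By Taylor's formula and \eqref{var},
\[
\E U-U(\hat w)\leq C_0B^{2-m}(\E w^2-\hat w^2)+O(\delta^3)\leq C_0B^{2-m}s^2+O(\delta^3).
\]
Again \eqref{bar} holds for large $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Suppose that $M$ is not $\mathbb R^n$. We have $\Delta(\rho^2/2)=n+O(\rho^{-\tau})$, and the Green function of $M$ is $O(d^{2-n})$ by \cite{LY}. Since $2<\tau<n$, there is a function $u$ with
\[
\Delta u=n,\qquad u=\tfrac12\rho^2+O(\rho^{2-\tau}),\qquad |\nabla u|=\rho+O(\rho^{1-\tau}).
\]
The function $2u-|\nabla u|^2$ tends to zero at infinity, and Bochner's formula gives
\[
\Delta(2u-|\nabla u|^2)\leq-2|\nabla^2u-g|^2 .
\]
By the strong maximum principle, either $\nabla^2u=g$ or this function is positive. The first case forces $M=\mathbb R^n$. Hence $\inf u>0$. Note also that $P_tu=u+nt$.

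We next construct an initial map. Replace $g,\rho,u$ by $\ell^2g,\ell\rho,\ell^2u$, with $\ell$ small. For a small constant $\beta_0>0$, define $\Phi_0(\rho,\theta)=(w,\theta)$ on $\{\rho\geq\beta_0\}$ by
\[
\rho=w+\beta_0(1+w)^{1-\gamma},
\]
and send the rest of $M$ to the vertex. Since $\Omega-1\asymp(1+w)^{-\gamma}$, this map has dilation at most $1-C_0^{-1}(1+\rho)^{-\gamma}$ with respect to $g_C$. As $\gamma<\tau$, it is $1$-Lipschitz for $g$ once $\ell$ is small.

For such $\ell$ we have $u\leq\frac12w^2+C_0(1+w)^{2-\gamma}$ on $M$, with $C_0$ independent of $B$. On the other hand,
\[
U\geq\tfrac12w^2+C_0^{-1}B^2(1+w)^{2-m}.
\]
Fix $B$ so large that Lemma \ref{step} holds and $U\circ\Phi_0\geq u$.

Let $\lambda=1+\eta_1\delta^2$, and let $\Theta$ be the map $(w,\theta)\mapsto(\lambda w,\theta)$ of $Z$. It satisfies
\[
|d\Theta|\leq\lambda(1+\eta_1\delta^2K_++C\delta^4),\qquad
U\circ\Theta\geq\lambda^2U-C\eta_1\delta^2(1-\vartheta)R^2 .
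\]
Fix $\eta_1>0$, independent of $\delta$, so small that the terms containing $\eta_1$ are absorbed by the gains in \eqref{lip} and \eqref{bar}. Then for any $1$-Lipschitz $\Phi$, the map $\Theta\circ\Phi^+$ is $\lambda_1$-Lipschitz, with $\lambda_1=\lambda(1+C\delta^{5/2})$, and
\begin{equation}\label{it}
U\circ\Theta\circ\Phi^+\geq\lambda^2\big(P_{s^2/2}(U\circ\Phi)-\tfrac n2s^2\big)-C\delta^3R^2 .
\end{equation}

Put $g_k=\lambda_1^{2k}g$ and $u_k=\lambda_1^{2k}u$, so that $\Delta_{g_k}u_k=n$. Define $\Phi_{k+1}=\Theta\circ\Phi_k^+$, using the metric $g_k$. Each $\Phi_k$ is $1$-Lipschitz for $g_k$. Suppose that $U\circ\Phi_k\geq(1-\varepsilon_k)u_k$, with $0\leq\varepsilon_k\leq\frac12$. Since $s^2\leq C\delta^2R^2$ and $R^2\leq C\,U\circ\Phi_{k+1}$, \eqref{it} gives
\[
\big(1+C\delta^2\varepsilon_k+C\delta^3\big)\,U\circ\Phi_{k+1}\geq\lambda^2(1-\varepsilon_k)u_k .
\]
So we may take
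\[
\varepsilon_0=0,\qquad \varepsilon_{k+1}=(1+C\delta^2)\varepsilon_k+C\delta^{5/2}.
\]

Choose $T$ with $\frac12\exp(\eta_1T)\inf u>U(0)$. For $k\leq k_1=\lfloor T/\delta^2\rfloor$ we have $\varepsilon_k\leq C\exp(CT)\delta^{1/2}$. This is less than $\frac12$ if $\delta$ is small, and then
\[
U\circ\Phi_{k_1}\geq\tfrac12\exp(\eta_1T)\inf u>U(0).
\]
Thus $\Phi_{k_1}$ misses the vertex, and its angular part is a continuous map $M\to Y$.

On a level set $\{\rho=\rho_1\}\cong Y$ with $\rho_1$ large, all the maps $\Phi_0,\dots,\Phi_{k_1}$ stay far from the vertex. Their consecutive angular parts are $C\delta$-close, hence homotopic, and the first is the identity. So a map of degree one modulo $2$ from this level set to $Y$ extends over the compact manifold which the level set bounds. This is impossible.
\end{proof}

\section{Proof of Theorem \ref{t3} and remarks}

\begin{proof}[Proof of Theorem \ref{t3}]
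If the curvature is unbounded, choose $(x_k,t_k)$ such that
\[
Q_k=|Rm|(x_k,t_k)=\sup_{t\leq t_k}|Rm|\to\infty,
\]
and rescale parabolically by $Q_k$. The volume hypothesis and Hamilton's compactness theorem give a complete non-flat limit flow. The normalizing term is bounded, so it disappears in the limit. The limit has zero scalar curvature, and hence is Ricci-flat by the evolution equation of the scalar curvature.

Its final time slice has $\int|Rm|^{n/2}<\infty$, and all its balls have volume at least $v_0\omega_nr^n$. By \cite[Theorem 1.5]{BKN}, a complete Ricci-flat manifold with these two properties is ALE. Its asymptotic volume ratio is $1/|\Gamma|\geq v_0>2/n$. This contradicts Theorem \ref{t2}.
\end{proof}

We have not proved the inequality $|\Gamma|\geq n/2$ in the even dimensions $6\leq n\leq22$, nor that Calabi's metric is the only case of equality. The threshold $24$ comes from the simple choice of $j$ in \S2 and is not meant to be optimal. For $n\leq10$, however, no admissible $j$ exists, since $x(N-x)>2N$ has no solution. Those dimensions would need an additional idea.

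\end{document}
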